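\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\begin{document}

\title{Test spaces for low-distortion embeddings into all $n$-dimensional Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Schechtman asked which metric spaces embed with bounded distortion into every Banach space of a given dimension. By the Alon--Milman theorem, a metric space which embeds into both $\ell_2^n$ and $\ell_\infty^n$ embeds into every Banach space of dimension $\exp(C\log^2n)$. We prove that this criterion is optimal. No fixed number of $n$-dimensional test spaces lowers the order of the exponent, and testing against all the spaces $\ell_p^n$ does not bring the dimension down to a power of $n$.

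These facts follow from our main result, a rigidity theorem. Given Banach spaces $Z_1,\dots,Z_r$, we construct a metric space with doubling constant at most $192$ which embeds into each of them, and which embeds into a superreflexive space $Y$ only if some $Z_i$ is crudely finitely representable in $Y$. In particular, every finite-dimensional normed space has a subset, with doubling constant bounded by an absolute constant, whose least distortion in each superreflexive space equals that of the whole space.
\end{abstract}

\tableofcontents

\section{Introduction}

We study a question raised by G.~Schechtman in 2013. It is the subject of the paper \cite{OR16} of Ostrovskii and Randrianantoanina.

\begin{problem}[Schechtman]\label{P:S}
Given $K$ and $n$, describe the metric spaces which can be embedded with distortion at most $K$ into every $n$-dimensional Banach space.
\end{problem}

The \emph{distortion} of an injective map is the product of its Lipschitz constant and the Lipschitz constant of its inverse. A metric space $M$ is \emph{$K$-embeddable} into $Y$ if some map $M\to Y$ has distortion at most $K$, and $c_Y(M)$ is the infimum of such $K$. For a Banach space $Z$ we put
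\[
\la_Y(Z)=\sup_{E}\ \inf\{\|T\|\,\|T^{-1}\|:\ T:E\to Y\text{ linear and injective}\},
\]
where $E$ runs over the finite-dimensional subspaces of $Z$. The \emph{doubling constant} of $M$ is the least $m$ such that every bounded subset of $M$ is covered by $m$ sets of at most half its diameter. Scalars are real, logarithms are natural, and $c,C$ denote positive absolute constants.

The known facts about Problem~\ref{P:S} are of three kinds.

\begin{itemize}
\item[{\bf (A)}] \emph{Examples.} Subsets of Euclidean spaces of dimension $O(\log n)$ qualify by the Dvoretzky theorem, and equilateral sets of exponential size qualify by a volume estimate. In \cite{OR16} this list was extended by metric compositions, ultrametrics, weighted diamonds and corals.

\item[{\bf (B)}] \emph{Necessary conditions.} A space which qualifies must embed into $\ell_2^n$ and into $\ell_\infty^n$. For normed spaces these two tests are sufficient, up to a polynomial change of the dimension. Indeed, a normed space which passes both is close to a Euclidean space of dimension $O(\log n)$.

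\item[{\bf (C)}] \emph{A sufficient condition.} Alon and Milman \cite{AM83} proved that every Banach space of dimension $\exp(C\log^2n)$ contains a good linear copy of $\ell_2^n$ or of $\ell_\infty^n$. So the two tests of {\bf (B)} are sufficient for all metric spaces, up to a quasi-polynomial change of the dimension (Corollary~\ref{C:suff}).
\end{itemize}

The argument in {\bf (C)} looks wasteful, because it ignores the metric space and embeds one of the two test spaces in its entirety. A metric space lying in two such different norms might be expected to be much easier to embed than either of them. This suggests the following form of Problem~\ref{P:S}.

\begin{problem}\label{P:test}
Suppose that a metric space embeds with bounded distortion into $\ell_2^n$ and $\ell_\infty^n$, or into each member of some other short list of $n$-dimensional spaces. From which dimension on must it embed with bounded distortion into every Banach space? Is a power of $n$ enough?
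\end{problem}

Our goal is to answer this problem by showing that nothing is wasted in {\bf (C)}. In Section~\ref{S:example} we associate with any separable Banach spaces $Z_1,\dots,Z_r$ of dimension at least $4$ a metric space $M$. It has doubling constant at most $192$, it is $48$-embeddable into each $Z_i$, and
\begin{equation}\label{E:main}
\min_i\la_Y(Z_i)\le 16\,r\,c_Y(M)\qquad\text{for every superreflexive space }Y.
\end{equation}
This is Theorem~\ref{T:main}, the main result of the paper. It says that $Y$ contains all metric spaces common to $Z_1,\dots,Z_r$ only for the obvious reason. For $r=1$ no constant is lost: every finite-dimensional normed space $Z$ has a subset $M$, with doubling constant at most $C$, such that $c_Y(M)=c_Y(Z)$ for all superreflexive $Y$.

In Section~\ref{S:tests} we derive three consequences.
\begin{enumerate}
\item For the tests $\ell_2^n$, $\ell_\infty^n$ and for distortion $K$, the logarithm of the dimension asked for in Problem~\ref{P:test} is of the exact order $\log^2n/\log K$ (Corollary~\ref{C:sharp}).
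\item Any $r$ test spaces of dimension $n$ require dimension at least $\exp\bigl(c\log^2n/(r\log(2rK))\bigr)$ (Theorem~\ref{T:r}).
\item The whole family $\ell_p^n$, $1\le p\le\infty$, requires dimension at least $\exp((\log n)^{3/2-o(1)})$ for fixed $K$ (Theorem~\ref{T:lp}).
\end{enumerate}
Thus two test spaces solve Problem~\ref{P:S} up to a quasi-polynomial change of the dimension, and no fixed number of test spaces does better. We do not obtain an intrinsic description of the class for a fixed $n$.

The closest earlier work concerns the question of Lang and Plaut \cite{LP01}, whether every doubling subset of a Hilbert space embeds into a finite-dimensional one. Its analogue for $L_p$, $p>2$, was disproved in \cite{LN14,BGN15}, and the question itself was answered negatively in the preprint \cite{OAI26}. Two ideas of Section~\ref{S:example} come from that preprint, which we cite from memory and from which we use no statement. One is to stack sheets over crossing strips at lacunary scales. The other is to use a lexicographically extremal derivative to keep the displacement between two sheets nearly constant along a strip. There the outcome is a large separated set in a bounded part of a finite-dimensional space. Here we route tubes in $\R^3$ so that only prescribed pairs of sheets meet. This allows one set to carry several norms at once, and it leads to linear embeddings in place of separated sets. The use of nearly maximal derivatives in uniformly convex spaces goes back at least to \cite{BJLPS99}, and linearization in an ultrapower is the method of \cite{HM82}.

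\section{Euclidean subspaces, cubes, and a sufficient condition}\label{S:known}

The results of this section are known or follow by known arguments.

\subsection{Euclidean subspaces}

We use the Dvoretzky--Rogers lemma and Milman's form of the Dvoretzky theorem. Below, $\ep_i$ are independent symmetric signs.

\begin{theorem}[\cite{DR50,Mil71}]\label{T:DR}
Every $N$-dimensional normed space contains vectors $x_1,\dots,x_s$, $s=\lfloor N/2\rfloor$, such that $\|x_i\|\ge\frac12$ and $\|\sum a_ix_i\|\le\|a\|_2$ for all $a\in\R^s$. If $\E\|\sum\ep_ix_i\|\ge C\sqrt n$, then their span has a subspace $2$-isomorphic to $\ell_2^n$.
\end{theorem}

\subsection{Subspaces close to $\ell_\infty^n$}

We need the Alon--Milman dichotomy with its dependence on the distortion. We derive it as in \cite{ST09}, from James's blocking argument \cite{Jam64} and the following selection theorem.

\begin{theorem}[\cite{Tal95}; see also \cite{ST09}]\label{T:Tal}
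Let $z_1,\dots,z_s$ be vectors in a normed space. Put $\mu=\E\|\sum\ep_iz_i\|$ and $w=\max_\pm\|\sum\pm z_i\|$.
\begin{itemize}
\item[{\bf (i)}] Some $s\mu/(2w)$ or more of them satisfy $\|\sum a_iz_i\|\le4\mu\max|a_i|$ for all scalars $a_i$.
\item[{\bf (ii)}] If all $\|z_i\|\ge1$, then some $s/(8w)$ or more of them satisfy $\|\sum a_iz_i\|\ge\frac12\max|a_i|$ for all scalars $a_i$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{P:AM}
If $2\le D\le n$ and $\log N\ge C\log^2n/\log D$, then every $N$-dimensional normed space has a subspace $2D$-isomorphic to $\ell_2^n$ or to $\ell_\infty^n$.
\end{proposition}

\begin{proof}
Take the vectors of Theorem~\ref{T:DR}. We may assume that $\frac12\le\mu\le C\sqrt n$, and we have $w\le\sqrt s$. Apply Theorem~\ref{T:Tal}(i) and multiply by $2$. We get $\sqrt s/4$ or more vectors of norm at least $1$ whose signed sums have norm at most $D^l$, where $l$ is a positive integer with $l\le C\log n/\log D$. Put $m=\lceil8Dn\rceil$. By the assumption on $N$ we can keep $m^l$ of these vectors.

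Split them into groups of $m$. Either all signed sums in some group have norm at most $D$, or each group has a signed sum of norm greater than $D$. In the second case, dividing these sums by $D$ gives $m^{l-1}$ vectors of norm at least $1$ with signed sums bounded by $D^{l-1}$, and we repeat. We end with $m$ vectors of norm at least $1$ and signed sums bounded by $D$. By Theorem~\ref{T:Tal}(ii), some $n$ of them are $2D$-equivalent to the basis of $\ell_\infty^n$.
\end{proof}

\begin{corollary}\label{C:suff}
A metric space which is $K$-embeddable into $\ell_2^n$ and into $\ell_\infty^n$, $n\ge2$, is $4K$-embeddable into every Banach space of dimension at least $\exp(C\log^2n)$.
\end{corollary}

\subsection{Superreflexive spaces}\label{S:super}

We use the following standard facts; see \cite{Enf72,BL00}. Finite-dimensional spaces are superreflexive. A superreflexive space $Y$ has an equivalent uniformly convex norm. Its ultrapower $Y_\U$ is superreflexive, and each finite-dimensional subspace of $Y_\U$ is $(1+\ep)$-isomorphic to a subspace of $Y$, for every $\ep>0$. A Lipschitz map from an open subset of $\R^k$ to $Y$ is differentiable almost everywhere. Almost every point is a Lebesgue point of its derivative, and on line segments the map is the integral of its derivative.

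\section{A new example: sheets over crossing tubes}\label{S:example}

Fix separable Banach spaces $Z_1,\dots,Z_r$ of dimension at least $4$. In each $Z_i$ take an Auerbach basis of a three-dimensional subspace, and identify this subspace with $\R^3$. Extend the coordinate functionals to $Z_i$ with norm $1$, and let $H_i$ be their common kernel. Then
\begin{equation}\label{E:split}
\tfrac14\max\{\|x\|_\infty,\|h\|\}\le\|x+h\|_{Z_i}\le4\max\{\|x\|_\infty,\|h\|\}\qquad(x\in\R^3,\ h\in H_i).
\end{equation}
Our example is a subset of the space
\[
W=\ell_\infty^3\oplus_\infty H_1\oplus_\infty\dots\oplus_\infty H_r .
\]
We write its elements as $w=(w_0,w_1,\dots,w_r)$ and regard $\R^3$ as its first summand.

\begin{definition}\label{D:labels}
A vector $w\in W$ is \emph{balanced} if $\max_{i\ge1}\|w_i\|<2\min_{i\ge1}\|w_i\|$. Balanced vectors form an open symmetric cone. It contains the open set
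\[
O=\{w:\ \|w_0\|_\infty<1,\ \ 1<\|w_i\|<2\text{ for }1\le i\le r\}.
\]
Choose increasing nonzero finite-dimensional subspaces $H_i^k\subset H_i$ with dense union, and put $W^k=\R^3\oplus H_1^k\oplus\dots\oplus H_r^k$. Fix a countable set $\V\subset O$ such that $\V\cap W^k$ is dense in $O\cap W^k$ for each $k$. Its elements are called \emph{labels}.
\end{definition}

\begin{definition}\label{D:pattern}
A \emph{pattern} consists of a finite nonempty set $V\subset\V$ and integers $\ell_1,\ell_2,\ell_3\ge100$. Join $u,v\in V$ by an edge if $u-v$ is balanced, and orient each edge arbitrarily. Let $m$ be the larger of the number of vertices and the number of edges. Number the vertices by distinct elements of $\{0,\dots,m-1\}$, and do the same for the edges. These choices depend only on $V$, and we use one letter for an object and its number. For $d\in\{1,2,3\}$ let
\[
I_d(\nu)=\bigcup_{k\equiv\nu\ (\mathrm{mod}\ m)}(2k\ell_d,\ 2k\ell_d+\ell_d).
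\]
The \emph{tubes} of the pattern are the following subsets of $\R^3$.
\begin{itemize}
\item For each vertex $u$, the set $T_1(u)=\R\times I_2(u)\times I_3(u)$, with label $u$.
\item For each edge $e=(u,v)$, the set $T_2(e)=I_1(e)\times\R\times I_3(u)$, with label $u$.
\item For each edge $e=(u,v)$, the set $T_3(e)=I_1(e)\times I_2(v)\times\R$, with label $v$.
\end{itemize}
The subscript is the \emph{direction} of the tube. We denote by $U(v)$ the union of the tubes with label $v$, and put $U(0)=\R^3$.
\end{definition}

So each label has a main tube in the first direction. For each edge, the main tubes of its two ends send out branches, and these two branches cross.

\begin{definition}\label{D:M}
Fix a sequence of patterns in which every pattern occurs infinitely often. Let $V_j$ and $U_j(v)$ refer to its $j$th term. Let $s_j$ be the least of $1$ and of the numbers $\|u_i-v_i\|$, where $1\le i\le r$, $u,v\in V_j\cup\{0\}$, and $u-v$ is balanced. Put $t_1=1$ and $t_{j+1}=s_jt_j/100$.

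An \emph{address} is a sequence $\om=(v^j)_{j\ge1}$ with $v^j\in V_j\cup\{0\}$ and with finitely many nonzero terms. The \emph{sheet} with this address is $\Omega_\om+\sum_jt_jv^j$, where
\[
\Omega_\om=(0,1)^3\cap\bigcap_jt_jU_j(v^j)
\]
is an open subset of $\R^3$. The space $M=M(Z_1,\dots,Z_r)\subset W$ is the union of all sheets.
\end{definition}

\begin{theorem}\label{T:main}
The space $M$ has doubling constant at most $192$ and is $48$-embeddable into each $Z_i$. Every superreflexive Banach space $Y$ satisfies
\[
\min_i\la_Y(Z_i)\le16\,r\,c_Y(M).
\]
If $r=1$, and $M'$ denotes $M$ regarded as a subset of $Z_1$ with the original norm, then $\la_Y(Z_1)\le c_Y(M')$.
\end{theorem}

By \eqref{E:split} the doubling constant of $M'$ is bounded by an absolute constant. For finite-dimensional $Z_1$ we also have $c_Y(M')\le c_Y(Z_1)\le\la_Y(Z_1)$. This gives the following statement, which is trivial in dimensions below $4$.

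\begin{corollary}\label{C:one}
Every finite-dimensional normed space $Z$ has a subset $M'$ with doubling constant at most $C$ such that $c_Y(M')=c_Y(Z)$ for every superreflexive $Y$. In particular, $\ell_2^n$ has such a subset with no bilipschitz embedding into any normed space of dimension $n-1$.
\end{corollary}

\begin{remark}\label{R:new}
Let $N$ be large and $n=\lfloor\exp(c\sqrt{\log N})\rfloor$. By Corollary~\ref{C:suff}, the space $M(\ell_2^n,\ell_\infty^n)$ is $192$-embeddable into every $N$-dimensional Banach space. It has no bilipschitz embedding into a normed space of dimension less than $n$, and $n$ exceeds every power of $\log N$. The weighted diamonds of \cite{OR16} avoid low-dimensional spaces because they have large equilateral subsets. The present example has none, since its doubling constant is bounded.
\end{remark}

The rest of this section contains the proof of Theorem~\ref{T:main}.

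\subsection{The space $M$ is doubling and embeds into each $Z_i$}

\begin{lemma}\label{L:tubes}
In every pattern, if $u,v\in V$ are distinct and not joined by an edge, then the distance between $U(u)$ and $U(v)$ is at least $100$. A set of diameter less than $100$ meets at most two of the sets $U(v)$, $v\in V$.
\end{lemma}

\begin{proof}
For $\nu\ne\nu'$ the sets $I_d(\nu)$ and $I_d(\nu')$ are at distance at least $100$. Consider two tubes with different labels. If one has direction $1$ and the other has direction $1$ or $3$, they are separated in the second coordinate. If their directions are $1$ and $2$, they are separated in the third coordinate. If they belong to different edges, they are separated in the first coordinate. So they are at distance at least $100$ unless they are $T_2(e)$ and $T_3(e)$ for the same edge $e$. Both assertions follow.
\end{proof}

Labels have norm at most $2$, so every address satisfies
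\begin{equation}\label{E:tail}
\Bigl\|\sum_{k>j}t_kv^k\Bigr\|\le\frac{s_jt_j}{40},\qquad
\Bigl\|\sum_{k\ge j}t_kv^k\Bigr\|\le\frac{5t_j}2 .
\end{equation}

\begin{lemma}\label{L:embed}
Let $p,p'\in M$ and $w=p-p'$. Then $\|w\|\le3\max\{\|w_0\|_\infty,\|w_i\|\}$ for each $i\ge1$. If the addresses of $p$ and $p'$ first differ at place $j$, then $\|w\|\ge\frac{19}{20}s_jt_j$.
\end{lemma}

\begin{proof}
If the addresses coincide, then $w\in\R^3$. Otherwise let $u\ne v$ be their terms at the first place $j$ where they differ.

Suppose that $u-v$ is balanced, and put $\mu=\min_{i\ge1}\|u_i-v_i\|\ge s_j$. By \eqref{E:tail},
\[
\tfrac{19}{20}\mu t_j\le\|w_i\|\le\tfrac{41}{20}\mu t_j\qquad(1\le i\le r),
\]
which gives both assertions.

Suppose that $u-v$ is not balanced. Then $u$ and $v$ are nonzero and not joined by an edge. By Lemma~\ref{L:tubes} the base points of $p$ and $p'$ in $(0,1)^3$ are at distance at least $100t_j$. By \eqref{E:tail} we get $\|w_0\|_\infty\ge95t_j$ and $\|w_i\|\le5t_j$ for $i\ge1$.
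\end{proof}

By Lemma~\ref{L:embed} and \eqref{E:split}, the map $w\mapsto w_0+w_i$ embeds $M$ into $Z_i$ with distortion at most $48$.

\begin{lemma}\label{L:doubling}
The doubling constant of $M$ is at most $192$.
\end{lemma}

\begin{proof}
Let $S\subset M$ have diameter $\rho>0$. We claim that $S$ splits into at most three parts, each lying within distance $\rho/16$ of a translate of $\R^3$. This is clear if all points of $S$ have the same address. Otherwise let $j$ be the first place where their addresses are not all equal.

If $t_j\le\rho/40$, one part suffices by the second inequality in \eqref{E:tail}. If $t_j>\rho/40$, the base points of $S$ form a set of diameter at most $\rho+5t_j<45t_j$. By Lemma~\ref{L:tubes} the $j$th term of the address then takes at most three values on $S$, counting $0$. We split $S$ accordingly. The claim follows from the first inequality in \eqref{E:tail}, since $s_jt_j\le\frac{20}{19}\rho$ by Lemma~\ref{L:embed}.

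Move the points of one part by at most $\rho/16$ into the translate of $\R^3$. They then lie in a cube of side $9\rho/8$. Cutting this cube into $64$ equal cubes divides the part into sets of diameter at most $9\rho/32+\rho/8<\rho/2$.
\end{proof}

\subsection{Embeddings of $M$ carry displacements along the tubes}

Let $Y$ be superreflexive. Let $\|\cdot\|_*$ be the norm of $W$ or, when $r=1$, possibly the equivalent norm of $Z_1$. Fix a map $F:M\to Y$ and numbers $0<a\le b$ such that
\begin{equation}\label{E:F}
a\|p-p'\|_*\le\|F(p)-F(p')\|_Y\le b\|p-p'\|_*\qquad(p,p'\in M).
\end{equation}
Fix also an equivalent uniformly convex norm $|\cdot|$ on $Y$, and let $\Lambda$ be a Lipschitz constant of $F$ from the norm of $W$ to $|\cdot|$. The aim of this subsection is the following statement.

\begin{proposition}\label{P:transport}
For every finite nonempty $V\subset\V$ and every $\eta>0$ there is a map $\psi:V\to Y$ such that $|\psi(v)|\le2\Lambda$ for all $v$, and
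\[
a\|u-v\|_*-\eta\le\|\psi(u)-\psi(v)\|_Y\le b\|u-v\|_*+\eta
\]
whenever $u-v$ is balanced.
\end{proposition}

For an address $\om=(v^j)$, the formula $F_\om(x)=F(x+\sum_jt_jv^j)$ defines a $\Lambda$-Lipschitz map on $\Omega_\om$. Let $\K\subset Y^3$ be the set of all triples
\[
DF_\om(x)=(\partial_1F_\om(x),\partial_2F_\om(x),\partial_3F_\om(x)),
\]
where $\om$ is any address, $F_\om$ is differentiable at $x$, and $x$ is a Lebesgue point of $DF_\om$. Then $\K$ is bounded and nonempty, and each $DF_\om$ takes values in $\K$ almost everywhere. Let $(\alpha_1,\alpha_2,\alpha_3)$ be the lexicographically largest point of the compact set
\[
\mathcal N=\overline{\{(|A_1|,|A_2|,|A_3|):\ A\in\K\}}\subset\R^3 .
\]

\begin{lemma}\label{L:stable}
For each $\ep>0$ there is $\delta(\ep)>0$ with the following property. Let $d\in\{1,2,3\}$, let $A\in\K$, and let $P$ be a Bochner integrable random vector with values in $\K$. Suppose that
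\[
\bigl||A_{d'}|-\alpha_{d'}\bigr|\le\delta(\ep)\quad\text{and}\quad|\E P_{d'}-A_{d'}|\le\delta(\ep)\qquad\text{for all }d'\le d .
\]
Then $\E|P_d-A_d|\le\ep$.
\end{lemma}

\begin{proof}
It suffices to fix $d$, take $A^k,P^k$ satisfying the hypotheses with $1/k$ in place of $\delta(\ep)$, and prove that $\E|P_d^k-A_d^k|\to0$. We show by induction on $d'\le d$ that, in probability,
\[
|P^k_{d'}|\to\alpha_{d'}\quad\text{and}\quad|P^k_{d'}-A^k_{d'}|\to0 .
\]
Since $\K$ is bounded, this is enough.

Assume the claim for all indices less than $d'$. By compactness and lexicographic maximality, a point of $\mathcal N$ whose first $d'-1$ coordinates are close to those of $\alpha$ has its next coordinate at most slightly above $\alpha_{d'}$. Hence $\E(|P^k_{d'}|-\alpha_{d'})_+\to0$.

Let $f_k$ be a functional of norm one for $|\cdot|$ with $f_k(A^k_{d'})=|A^k_{d'}|$. Then $\E f_k(P^k_{d'})\to\alpha_{d'}$ and $f_k(P^k_{d'})\le|P^k_{d'}|$. It follows that both $f_k(P^k_{d'})$ and $|P^k_{d'}|$ tend to $\alpha_{d'}$ in probability. Therefore $|P^k_{d'}+A^k_{d'}|\to2\alpha_{d'}$ in probability, and uniform convexity completes the inductive step.
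\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:transport}]
\emph{Choice of the pattern.} Let $m$ be the number attached to $V$ in Definition~\ref{D:pattern}, and let $\kappa>0$ be small. Once $\ell_d$ has been chosen, put
\[
\ep_d=\frac{\kappa}{m\ell_d},\qquad\delta_d=\delta(\ep_d).
\]
Choose integers $\ell_3,\ell_2,\ell_1,R\ge100$, in this order, so that
\begin{equation}\label{E:order}
\ell_3=100,\quad\ell_2\ge\frac{8\Lambda}{\delta_3},\quad
\ell_1\ge\frac{8\Lambda}{\min\{\delta_2,\delta_3\}},\quad
R\ge\frac{8\Lambda}{\min\{\delta_1,\delta_2,\delta_3\}} .
\end{equation}
We use the pattern given by $V$ and $\ell_1,\ell_2,\ell_3$. It has period $2m\ell_d$ in direction $d$. The box $Q=\prod_d(0,2m\ell_dR)$ consists of $R^3$ period cells, and each tube fills the fraction $(2m)^{-2}$ of it. Let $\delta_*$ be the least of the six numbers $\ep_d$ and $\delta_d/2$.

\emph{Choice of the location.} Take $A=DF_\om(x_0)\in\K$, with $x_0$ a Lebesgue point, such that $\bigl||A_d|-\alpha_d\bigr|\le\delta_*$ for $d=1,2,3$. Take a large $j$, beyond the nonzero terms of $\om$, at which our pattern occurs. Let $x_j$ be a point nearest to $x_0$ in the lattice $t_j\prod_d(2m\ell_d\mathbb Z)$. If $j$ is large enough, then $x_j+t_jQ\subset\Omega_\om$, and the map
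\[
G_0(y)=t_j^{-1}F_\om(x_j+t_jy),\qquad y\in Q,
\]
satisfies
\begin{equation}\label{E:base}
\frac1{\operatorname{vol}(Q\cap T)}\int_{Q\cap T}|\partial_dG_0-A_d|\le\delta_*
\quad\text{for every tube $T$ and every $d$.}
\end{equation}
For $v\in V$ let $\om v$ be the address obtained from $\om$ by putting $v$ at place $j$. On $Q\cap U(v)$ define
\[
G_v(y)=t_j^{-1}F_{\om v}(x_j+t_jy),\qquad g_v=G_v-G_0 .
\]
Then $|g_v|\le2\Lambda$, and $DG_v\in\K$ almost everywhere. By \eqref{E:F},
\begin{equation}\label{E:cross}
a\|u-v\|_*\le\|g_u(y)-g_v(y)\|_Y\le b\|u-v\|_*\qquad(y\in Q\cap U(u)\cap U(v)).
\end{equation}

\emph{The displacement is nearly constant along each tube.} Let $T$ be a tube with direction $d$ and label $v$. Let $y$ be uniformly distributed in $Q\cap T$, and put $P=DG_v(y)$. The set $Q\cap T$ is a disjoint union of boxes. Their side in direction $d$ is at least $R$, and their side in a direction $d'\ne d$ is $\ell_{d'}$. Integration along lines bounds $|\E\,\partial_{d'}g_v(y)|$ by $4\Lambda$ divided by the side in direction $d'$. By \eqref{E:order}, this is at most $\delta_d/2$ for every $d'\le d$. Together with \eqref{E:base} it gives
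\[
|\E P_{d'}-A_{d'}|\le\delta_d\qquad(d'\le d).
\]
Lemma~\ref{L:stable} yields $\E|P_d-A_d|\le\ep_d$. Using \eqref{E:base} again, we obtain
\begin{equation}\label{E:along}
\E|\partial_dg_v(y)|\le2\ep_d .
\end{equation}

\emph{Choice of the lines.} Pick one of the $R^3$ period cells uniformly at random, and let $o$ be its lower corner. Independently pick $\xi$ uniformly in $\prod_d(0,\ell_d)$. For $\nu_1,\nu_2,\nu_3\in\{0,\dots,m-1\}$ put
\[
y(\nu_1,\nu_2,\nu_3)=o+\xi+(2\ell_1\nu_1,2\ell_2\nu_2,2\ell_3\nu_3).
\]
In each tube we take the segment which has the direction of the tube, crosses the chosen cell from face to face, and passes through the points
\[
y(\cdot,u,u)\text{ for }T_1(u),\qquad y(e,\cdot,u)\text{ for }T_2(e),\qquad y(e,v,\cdot)\text{ for }T_3(e).
\]
Here $e=(u,v)$ in the last two cases. A uniformly random point of the random segment in $T$ is uniformly distributed in $Q\cap T$. So by \eqref{E:along}, the expected variation along this segment of the function $g$ belonging to the label of $T$ is at most $2m\ell_d\cdot2\ep_d=4\kappa$. There are at most $3m$ tubes. We fix $o$ and $\xi$ for which the sum of all these variations is at most $12m\kappa$.

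Define $\psi(u)=g_u(y(0,u,u))$. Let $e=(u,v)$ be an edge and put $y_e=y(e,v,u)$. The segments in $T_1(u)$ and $T_2(e)$ lead from $y(0,u,u)$ through $y(e,u,u)$ to $y_e$. The segments in $T_1(v)$ and $T_3(e)$ lead from $y(0,v,v)$ through $y(e,v,v)$ to $y_e$. Hence
\[
|\psi(u)-g_u(y_e)|+|\psi(v)-g_v(y_e)|\le12m\kappa .
\]
For small $\kappa$ the proposition follows from \eqref{E:cross} at $y_e$.
\end{proof}

\subsection{Embeddings of $M$ yield linear embeddings}

We keep the map $F$ of \eqref{E:F}, and let $\U$ be a free ultrafilter on $\mathbb N$.

\begin{proposition}\label{P:linear}
For each $k$ there is a linear map $L:W^k\to Y_\U$ such that
\begin{equation}\label{E:L}
a\|w\|_*\le\|Lw\|\le b\|w\|_*
\end{equation}
whenever $w\in W^k$ is balanced or belongs to $\R^3$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{P:transport} to finite sets increasing to $\V$, with $\eta\to0$, and pass to the ultrapower. We get a map $\psi:\V\to Y_\U$ such that
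\begin{equation}\label{E:psi}
a\|u-v\|_*\le\|\psi(u)-\psi(v)\|\le b\|u-v\|_*\quad\text{whenever $u-v$ is balanced.}
\end{equation}
Let $B$ be an open ball of $W^k$ such that the concentric ball of $25$ times its radius lies in $O$. Choose $h=(0,h_1,\dots,h_r)\in W^k$ with all $\|h_i\|=1$.

Let $u,v\in\V\cap B$ and $\rho=\|u-v\|>0$. There is a label $z\in W^k$ within distance $\rho$ of $u+10\rho h$. The components of $z-u$ and of $z-v$ with indices $i\ge1$ have norms between $8\rho$ and $12\rho$, so both vectors are balanced. Applying \eqref{E:psi} twice, we see that $\psi$ is Lipschitz on $\V\cap B$. Hence it extends to a Lipschitz map on $B$. The extension satisfies \eqref{E:psi}, because being balanced is an open condition.

Let $L$ be the derivative of the extension at some point of $B$. Multiples of a balanced vector by nonzero scalars are balanced, so \eqref{E:L} holds for balanced $w$. A vector $x\in\R^3$ is the limit of the balanced vectors $x+th$ as $t\to0$, so \eqref{E:L} holds for $x$ too.
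\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
It remains to prove the two inequalities. If $r=1$, each vector of $W^k$ is balanced or lies in $\R^3$. With the norm of $Z_1$ as $\|\cdot\|_*$, Proposition~\ref{P:linear} and Section~\ref{S:super} give $\la_Y(Z_1)\le b/a$. This proves the last assertion.

Now let $r$ be arbitrary, and let $\|\cdot\|_*$ be the norm of $W$. Fix $k$, and let $L_i$ be the restriction of $L$ to $\R^3\oplus_\infty H_i^k$. A vector of this subspace which is not in $\R^3$ is the midpoint of two balanced vectors of the same norm: fill the other components with opposite vectors of the same length as the $i$th one. Hence $\|L_i\|\le b$.

Let $\mu_i$ be the minimum of $\|L_iw\|/\|w\|$, attained at $w^i=(x^i,h^i)$. We claim that
\begin{equation}\label{E:sum}
\mu_1+\dots+\mu_r\ge a .
\end{equation}
If some $h^i=0$, then $\mu_i\ge a$. Otherwise normalize so that all $\|h^i\|=1$. By convexity there are signs for which $\|\sum\pm x^i\|_\infty\ge\max_i\|x^i\|_\infty$. With these signs, $w=\sum\pm w^i$ is balanced and $\|w\|\ge\max_i\|w^i\|$. Therefore
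\[
a\|w\|\le\|Lw\|\le\sum_i\mu_i\|w^i\|\le\|w\|\sum_i\mu_i ,
\]
which proves \eqref{E:sum}.

So some $L_i$ has distortion at most $rb/a$, and one index $i$ serves for infinitely many $k$. By \eqref{E:split} and Section~\ref{S:super}, this index satisfies $\la_Y(Z_i)\le16rb/a$.
\end{proof}

\begin{remark}\label{R:finite}
If $Y$ is finite-dimensional and $c_Y(M)>K$, then by compactness some finite subset of $M$ is not $K$-embeddable into $Y$. Thus all examples of the next section can be taken finite.
\end{remark}

\section{Families of test spaces}\label{S:tests}

Theorem~\ref{T:main} reduces Problem~\ref{P:test} to a linear question: we must find a space of large dimension which contains none of the given test spaces. We use two estimates in $\ell_q$. The first is the cotype inequality
\begin{equation}\label{E:cotype}
\max_\pm\Bigl\|\sum\pm y_i\Bigr\|_q\ge\Bigl(\sum\|y_i\|_q^q\Bigr)^{1/q}\qquad(2\le q<\infty),
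\end{equation}
which follows by averaging over signs in each coordinate. The second is a selection lemma in the spirit of \cite{BT90}. In its statement $|y|$ is the coordinatewise absolute value.

\begin{lemma}\label{L:select}
Let $k=n^{1/8}$, $2\le q\le\frac14\log n$ and $N^{1/q}\le k$. Let $y_1,\dots,y_n\in\ell_q^N$ satisfy $\|\sum a_iy_i\|_q\le\|a\|_2$ for all $a$. Let $S$ contain each index independently with probability $k/n$. Then
\[
\E\Bigl\|\sum_{i\in S}|y_i|\Bigr\|_q\le3k^{1/q}.
\]
\end{lemma}

\begin{proof}
Call an entry $y_i(t)$ large if $|y_i(t)|\ge n^{-1/4}$. The other entries contribute at most $N^{1/q}n^{-1/4}\E|S|\le1$ to the expectation.

For each coordinate $t$ we have $\sum_iy_i(t)^2\le1$, so at most $\sqrt n$ of the entries $y_i(t)$ are large. Let $J_t$ be the number of those with $i\in S$. By H\"older's inequality, the $q$th power of the sum of their absolute values is at most $J_t^{q-1}$ times the sum of their $q$th powers. Given that one particular large entry is selected, the expectation of $J_t^{q-1}\le2^{q(J_t-1)}$ is at most $(1+2^qk/n)^{\sqrt n}\le e$. Hence the $q$th moment of the norm of the large part is at most $e(k/n)\sum_i\|y_i\|_q^q\le ek$. Finally, $1+(ek)^{1/q}\le3k^{1/q}$.
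\end{proof}

When $k\ge16$, Chebyshev's inequality also gives $|S|\ge k/2$ with probability at least $3/4$.

\subsection{No fixed number of test spaces improves the criterion}

\begin{theorem}\label{T:r}
Let $K\ge1$ and $r\log(2rK)\le c\log n$. For any Banach spaces $Z_1,\dots,Z_r$ of dimension at least $n$ there is a finite metric space, with doubling constant at most $192$, which is $48$-embeddable into each $Z_i$ and is not $K$-embeddable into some space $\ell_q^N$ with
\[
\log N\ge\frac{c\log^2n}{r\log(2rK)} .
\]
\end{theorem}

\begin{proof}
We may assume that each $Z_i$ has dimension $n$. Put
\[
D=17rK,\quad k=\lfloor n/2\rfloor^{1/8},\quad\Delta=\frac{\log(37D^2)}{\log k},\quad
q_j=\frac1{j\Delta}\ \ (1\le j\le r+1).
\]
For small $c$ we have $k\ge16$ and $2\le q_j\le\log k$. Let $N=\lfloor k^{q_{r+1}}\rfloor$. This number satisfies the required estimate.

We claim that an $n$-dimensional space $Z$ embeds linearly with distortion at most $D$ into at most one of the spaces $\ell_{q_j}^N$. Suppose that $p<q$ are two of the exponents, and that $T_p,T_q$ are embeddings with $\|z\|/D\le\|Tz\|\le\|z\|$. Take vectors $x_i\in Z$ as in Theorem~\ref{T:DR}, and apply Lemma~\ref{L:select} to the $\lfloor n/2\rfloor$ vectors $T_qx_i$. By Markov's inequality there is a set $S$ with $|S|\ge k/2$ and
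\[
\max_\pm\Bigl\|\sum_{i\in S}\pm x_i\Bigr\|\le12Dk^{1/q}.
\]
By \eqref{E:cotype} for the vectors $T_px_i$, the left side is at least $k^{1/p}/(3D)$. Thus $37D^2=k^\Delta\le k^{1/p-1/q}\le36D^2$, which is impossible.

There are $r+1$ exponents and $r$ test spaces. So some $Y=\ell_{q_j}^N$ satisfies $\la_Y(Z_i)\ge D$ for all $i$. Theorem~\ref{T:main} gives $c_Y(M(Z_1,\dots,Z_r))>K$, and Remark~\ref{R:finite} gives a finite example.
\end{proof}

Let $\tau(n,K)$ be the least $N$ such that every metric space which is $48$-embeddable into both $\ell_2^n$ and $\ell_\infty^n$ is $K$-embeddable into every Banach space of dimension at least $N$.

\begin{corollary}\label{C:sharp}
If $192\le K\le n^c$, then
\[
c\,\frac{\log^2n}{\log K}\le\log\tau(n,K)\le C\,\frac{\log^2n}{\log K}.
\]
\end{corollary}

\begin{proof}
Use Theorem~\ref{T:r} with $r=2$, and Proposition~\ref{P:AM} with $D=K/96$.
\end{proof}

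\subsection{The spaces $\ell_p^n$ do not suffice in polynomial dimension}

\begin{theorem}\label{T:lp}
Let $n\ge C$ and $1\le K\le n^c$. There is a finite metric space, with doubling constant at most $192$, which is $300$-embeddable into $\ell_p^n$ for every $1\le p\le\infty$, and is not $K$-embeddable into some $N$-dimensional space with a $1$-symmetric basis, where
\[
\log N\ge\frac{c(\log n)^{3/2}}{\sqrt{\log(K\log n)}} .
\]
\end{theorem}

The target is a space in which the exponent governing disjoint sums increases with the size of the support.

\begin{lemma}\label{L:curved}
Let $n\ge C$, $l=\log n$, $L=\log N$, and $l\le L\le l^{3/2}$. Put $\beta=l^3/(6144L^2)$. There is an $N$-dimensional space $Y$ with a $1$-symmetric basis such that $\la_Y(\ell_p^n)^2\ge e^\beta/(48l)$ for all $2\le p\le\infty$.
\end{lemma}

\begin{proof}
Put
\[
k=n^{1/8},\quad\sigma=\frac l{24L},\quad\gamma=\frac{\sigma l}{16L},\quad
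J=\Bigl\lceil\frac\sigma\gamma\Bigr\rceil+1,\quad\theta_j=\sigma+j\gamma\ \ (0\le j\le J).
\]
Then $\beta=\gamma^2L/\sigma$, $k^\gamma=e^{2\beta}$, $J+1\le l$, and $\sigma\le\theta_j\le3\sigma$. Each exponent $q=1/\theta_j$ satisfies the conditions of Lemma~\ref{L:select}. Let $Y$ be $\R^N$ with the norm
\[
\|x\|=\max_{0\le j\le J}\|x\|_{(j)},\qquad\|x\|_{(j)}=e^{-\beta j^2/2}\|x\|_{1/\theta_j}.
\]
Call $j$ \emph{active} for $x$ if $\|x\|=\|x\|_{(j)}$. We claim that
\begin{equation}\label{E:next}
\text{if $j$ is active for $x\ne0$, then $j<J$ and }\|x\|_{(j+1)}\ge e^{-\beta}\|x\| .
\end{equation}
Indeed, the function $\theta\mapsto\log\|x\|_{1/\theta}$ is convex, nondecreasing and $L$-Lipschitz. So $f(j)=\log\|x\|_{(j)}$ satisfies $f(J)-f(J-1)\le\gamma L-\beta(J-\frac12)<0$. Also $f(1)\ge f(0)-\beta/2$, and $f(j+1)-2f(j)+f(j-1)\ge-\beta$ for $0<j<J$. These three inequalities give \eqref{E:next}.

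Suppose that $y_1,\dots,y_n\in Y$ satisfy $\|a\|_p/D\le\|\sum a_iy_i\|\le\|a\|_p$ for all $a$. Form $\lceil2lk\rceil$ disjoint random sets by placing the indices independently, each index going to each set with probability $k/n$. Write $z_S=\sum_{i\in S}y_i$. Call a set $S$ good if
\[
|S|\ge k/2\quad\text{and}\quad\|z_S\|_{(j)}\le12lk^{\theta_j}\ \text{ for all }j .
\]
By Lemma~\ref{L:select} and Markov's inequality, each set is good with probability at least $\frac12$. So for some outcome there are at least $lk$ good sets. Among them we find $\lceil k\rceil$ sets whose vectors $z_S$ have a common active index $j$. For any of these,
\begin{equation}\label{E:active}
\frac{k^{1/p}}{2D}\le\|z_S\|=\|z_S\|_{(j)}\le12lk^{\theta_j}.
\end{equation}
The $\lceil k\rceil$ vectors $z_S/|S|^{1/p}$ have norm at least $1/D$, and their signed sums have norm at most $2k^{1/p}$. By \eqref{E:next}, and by \eqref{E:cotype} with $q=1/\theta_{j+1}$,
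\[
k^{\theta_j+\gamma}e^{-\beta}/D\le2k^{1/p}.
\]
Together with \eqref{E:active} this gives $e^\beta=k^\gamma e^{-\beta}\le48lD^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lp}]
By \cite{FLM77} there is an absolute constant $c_0\in(0,1)$ such that, with $n'=\lfloor c_0n\rfloor$, each $\ell_p^n$ with $1\le p\le2$ contains a $2$-isomorphic copy of $\ell_2^{n'}$. Put $l=\log n'$. As test spaces take the spaces $\ell_p^{n'}$ with $1/p=i/l$, for integers $0\le i\le l/2$. Their number $r$ is at most $l$, and each $\ell_p^{n'}$ with $p\ge2$ is $e$-isomorphic to one of them. Hence the associated space $M$ is $96e$-embeddable into $\ell_p^n$ for every $1\le p\le\infty$.

Apply Lemma~\ref{L:curved} to $n'$, with $N=\lfloor\exp(c_1l^{3/2}/\sqrt{\log(Kl)})\rfloor$. If $c_1$ is a small absolute constant, then $e^\beta/(48l)>(16lK)^2$. If $c$ is small and $C$ is large in terms of $c_1$, then $l\le L\le l^{3/2}$. Theorem~\ref{T:main} gives $c_Y(M)>K$, and Remark~\ref{R:finite} finishes the proof.
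\end{proof}

Our examples depend on the interaction of many scales, and by Assouad's theorem \cite{Ass83} their snowflakes embed into Euclidean spaces of bounded dimension. So the following case of Problem~\ref{P:test} remains open.

\begin{problem}
Suppose that $(X,d^{1/2})$ embeds with bounded distortion into $\ell_2^n$ and into $\ell_\infty^n$, where $d$ is a metric. Must it embed with bounded distortion into every Banach space of dimension $n^{O(1)}$?
\end{problem}

\end{document}
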